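# Beyond the Riemann Ellipsoids: Rotating Figures with Internal Motion and $m$-fold Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the irrotational Riemann ellipsoids are the first of infinitely many families of steadily rotating figures of a homogeneous self-gravitating ideal liquid. For every $m\ge3$, $m\neq5$, a family of smooth irrotational figures with $m$-fold symmetry bifurcates from the ball. They are neither ellipsoids nor bodies of revolution, and the liquid does not move rigidly. As there is no surface tension, the problem has small divisors, and the figures are obtained for a set of amplitudes of density one at the bifurcation point. The proof combines a pseudo-differential normal form on the sphere with a Nash–Moser iteration. The non-degeneracy condition is computed in closed form and verified for every $m$.

## 1 Introduction

The theory of the shape of a rotating liquid mass begins with Newton's computation of the flattening of the Earth. MacLaurin and Jacobi find exact ellipsoidal figures in rigid rotation. Poincaré and Liapunov then show that the ellipsoids are not the only ones, since infinitely many families of rigidly rotating figures branch off from them [6, 17].

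Dirichlet, Dedekind and Riemann give up rigidity. They assume that the velocity is linear in the coordinates, and Riemann classifies the resulting ellipsoids whose shape turns steadily while the liquid circulates inside. Their stability is studied by Chandrasekhar [6] and by Fassò and Lewis [8]. Mokhtari, Palacián and Yanguas [19] establish the pitchfork, saddle-centre and Hamiltonian-Hopf bifurcations that they undergo. These bifurcations take place in Dirichlet's finite-dimensional system, where every solution is an ellipsoid.

It is natural to ask for the counterpart of the Poincaré–Liapunov theory. Are there non-axisymmetric steady figures with internal motion other than ellipsoids, or do Riemann's figures owe their existence to the linear ansatz? The question arises in the fission theory surveyed by Lebovitz [15]. Non-ellipsoidal disturbances of Riemann ellipsoids have been treated at the linear level [6, 13, 16], and non-ellipsoidal figures with internal motion have been sought numerically [7]. We know of no existence proof for a steady figure of a homogeneous liquid, held by gravity alone, whose surface moves with respect to the liquid and is neither an ellipsoid nor a surface of revolution.

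In this paper we construct such figures (Theorem 3.2). The irrotational curve of $S_2$-ellipsoids in [19] leaves the ball along the sectorial harmonic of degree two. We show that a family of irrotational figures leaves it along the sectorial harmonic of each degree $m\ge3$, $m\ne5$. These figures are to Riemann's ellipsoids what Burbea's vortex patches [5] are to Kirchhoff's ellipse. They are also Stokes waves travelling around a liquid planet.

The difficulty is absent for rigid figures. When the liquid streams along the surface, short gravity waves crossing the stream almost at right angles can be nearly stationary, and this produces small divisors. Surface tension removes them, and rotating capillary drops are obtained by Baldi, Julin and La Manna [3] through classical bifurcation theory. Without surface tension, the closest result is that of Iooss and Plotnikov [11] on doubly periodic waves on a flat ocean; see also [1, 9].

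We follow the general plan of [11], which is to straighten the surface flow, simplify the linearised operator and apply a Nash–Moser scheme. The decoupling and averaging steps are those of [2, 4], the average along great circles is Weinstein's [22], and iterations with a proportional loss of derivatives go back to [18]. Three points are specific to our problem. The surface flow has stagnation points, and the resonant waves pass through them, so we reduce the operator to an axisymmetric one rather than to constant coefficients. We obtain the high-norm estimates from a frequency localisation argument that needs no tame symbolic calculus. Finally, there is no physical parameter to adjust, so the amplitude alone must move the divisors, and this requires an explicit third-order computation.

Section 2 sets up the equations and Section 3 states the theorem. Section 4 constructs the normal form, Section 5 follows the small divisors along the branch, and Section 6 inverts the linearised operator. The iteration is carried out in Section 7, and Section 8 contains the conclusions. The explicit computations are in Appendices A and B.

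## 2 Formulation of the problem

We choose the unit of time so that the potential of the liquid region $D$ is
$$U(x)=-\frac{3}{4\pi}\int_D\frac{dx'}{|x-x'|}.$$
Let $r,\vartheta,\theta$ be the radius, colatitude and longitude, and let $\varpi=r\sin\vartheta$. A *steady irrotational figure* is a solution $(D,\varphi,\Omega)$ of
$$\Delta\varphi=0\ \text{ in } D,\qquad (\nabla\varphi-\Omega\partial_\theta)\cdot n=0,\quad B=0\ \text{ on }\partial D,\tag{1}$$
where
$$B=\tfrac12|\nabla\varphi|^2-\Omega\varphi_\theta+U+1 .$$
Turning $D$ and $\varphi$ about the vertical axis with angular velocity $\Omega$ gives a solution of the free-boundary Euler–Poisson equations. Its pressure per unit density is $-B$, which is positive in $D$ because $\Delta B>0$. The constant $1$ only fixes the size of the body.

Put $y=(r^3-1)/3$, so that the volume element is $dy$ times the area element of $S^2$. We write $\partial D=\{y=\eta\}$ and $\psi=\varphi|_{\partial D}$, where $\eta,\psi$ are functions on $S^2$. Decompose the relative velocity as $\nabla\varphi-\Omega\partial_\theta=v^y\partial_y+w$, with $w$ tangent to $S^2$. For $u=(\eta,\psi)$, problem (1) is equivalent to $F(u,\Omega)=0$, where
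$$F_1=B-\varphi_yF_2,\qquad F_2=v^y-w\cdot\nabla\eta=G\psi+\Omega\eta_\theta .$$
Here everything is evaluated on $\partial D$, and $G=G(\eta)$ is the Dirichlet–Neumann operator, with the flux measured per unit solid angle.

We work in the space $\mathcal S$ of smooth pairs that are invariant under the equatorial reflection and under $\theta\mapsto\theta+2\pi/m$, with first component even and second component odd in $\theta$. The map $F$ preserves these symmetries.

We write $\|\cdot\|_s$ for the norm of $H^s(S^2)$ and $\Psi^a$ for the Fréchet space of pseudo-differential operators of order $a$ and type $(1,0)$. Principal symbols are taken modulo order $a-\frac12$. The word *near* refers to a neighbourhood in the $C^\infty$ topology, hence to a small ball for some norm $\|\cdot\|_{s_0}$. If a map between Fréchet spaces is smooth, any given seminorm of it and of its first two derivatives is bounded near a given point. Smoothness may be tested along smooth curves [12].

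We use two standard consequences of elliptic theory.

* The map $F$ is smooth and tame in the sense of Hamilton [10, Part II]. Indeed, after a radial diffeomorphism, $\varphi$ solves a coercive Dirichlet problem in the unit ball and $U$ a coercive transmission problem, with coefficients depending tamely on $\eta$.
* The operator $G\in\Psi^1$, and the single layer operator $S\in\Psi^{-1}$ with kernel $3/(4\pi|x-x'|)$, $x,x'\in\partial D$, are symmetric on $L^2(S^2)$ and depend smoothly on $\eta$. This follows from the layer potential construction [21, Ch. 7]. The principal symbol $\sigma_G(\xi)$ is the length of $\xi$ on $\partial D$, multiplied by the area of $\partial D$ per unit solid angle.

The following is the spherical form of Lannes' linearisation formula [14].

**Lemma 2.1.** *Let $\mathcal M(\eta',\psi')=(\eta',\psi'-\varphi_y\eta')$ and $a=B_y-\varphi_{yy}F_2$. Then*
$$D_uF=\mathcal M^*\mathcal L\mathcal M,\qquad \mathcal L=\begin{pmatrix}a-S& w\cdot\nabla\\ -\operatorname{div}(w\,\cdot)&G\end{pmatrix}.$$

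*Proof.* The variation $\varphi'$ is harmonic, with boundary value $\chi=\psi'-\varphi_y\eta'$. Since the relative velocity is divergence free, $F_2'=G\chi-\operatorname{div}(w\eta')$. The variation of $B|_{\partial D}$ is
$$B_y\eta'-S\eta'+w\cdot\nabla\chi+F_2\varphi'_y,$$
and that of $\varphi_y|_{\partial D}$ is $\varphi_y'+\varphi_{yy}\eta'$. Hence $F_1'+\varphi_yF_2'=(a-S)\eta'+w\cdot\nabla\chi$. ∎

## 3 The equilibria: figures bifurcating from the ball

The unit ball $u=0$ solves (1) for every $\Omega$. The spherical harmonics occurring in $\mathcal S$ have degree $l$ and order $k$ with
$$k\in m\mathbb Z,\qquad l\ge|k|,\qquad l-k\ \text{even}.\tag{2}$$
On the pair $P_l^k\cos k\theta$, $P_l^k\sin k\theta$, the operator $D_uF(0,\Omega)$ is
$$\begin{pmatrix}\frac{2(l-1)}{2l+1}&-\Omega k\\-\Omega k&l\end{pmatrix}.$$
For $k=0$ only the first entry is present, and it is non-zero because $l$ is even. For $k\ne 0$ the determinant is $\omega_l^2-\Omega^2k^2$, where $\omega_l^2=2l(l-1)/(2l+1)$ gives Kelvin's frequencies. We set $\Omega_0=\omega_m/m$.

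**Lemma 3.1.** *Let $m\ge3$, $m\ne5$. For the pairs (2) with $l\ge2$ and $(k,l)\neq(m,m)$,*
$$|\omega_l/\Omega_0-k|\ge c\,l^{-3/2}.$$

*Proof.* Only $0<k\le C\sqrt l$ needs attention. The number $\omega_l^2/\Omega_0^2-k^2$ is rational with denominator $O(l)$, so it suffices to show that it is not zero. With $k=jm$, it vanishes when
$$\frac{l(l-1)}{2l+1}=j^2\,\frac{m(m-1)}{2m+1}.$$
If $j=1$ then $l=m$. If $j\geq2$ then $l>m$. Since $\gcd(l(l-1),2l+1)$ divides $3$, the number $2l+1$ divides $3(2m+1)$, and so $l=3m+1$. This gives $j^2=3+4/(m-1)$, that is, $m=5$. ∎

Our main result is the following.

**Theorem 3.2.** *Let $m\ge3$, $m\ne5$. There are $\varepsilon_0,C>0$ and a measurable set $\mathcal E\subset(0,\varepsilon_0)$ with*
$$\operatorname{meas}\big((0,\varepsilon)\setminus\mathcal E\big)\le C\varepsilon^3\qquad(0<\varepsilon<\varepsilon_0),$$
*such that for each $\varepsilon\in\mathcal E$ problem (1) has a $C^\infty$ solution with the symmetries of $\mathcal S$. Its boundary, potential and angular velocity satisfy*
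$$r=1+\varepsilon\sin^m\vartheta\cos m\theta+O(\varepsilon^2),\qquad \varphi=\varepsilon\Omega\,\varpi^m\sin m\theta+O(\varepsilon^3),$$
$$\Omega^2=\frac{2(m-1)}{m(2m+1)}\big(1+\sigma_m\varepsilon^2+o(\varepsilon^2)\big),$$
*where $\sigma_m>0$ is given by (A.4).*

These figures are not bodies of revolution. They are not ellipsoids either, since an ellipsoid with an axis of order $m\ge3$ is a spheroid. The proof occupies the rest of the paper.

By Lemma 3.1, the kernel of $D_uF(0,\Omega_0)$ is spanned by
$$Y=\sin^m\vartheta\,(\cos m\theta,\ \Omega_0\sin m\theta).$$
For $v=\nu Y+v^\perp\in\mathcal S$, with $v^\perp\perp Y$, put
$$X(\varepsilon,v)=\big(\varepsilon(Y+v^\perp),\ \Omega_0+\nu\big),\qquad \mathcal F_\varepsilon(v)=\varepsilon^{-1}F(X(\varepsilon,v)),$$
and let $X_0=(0,\Omega_0)$. The map $\mathcal F$ is smooth and tame, also at $\varepsilon=0$. Thus there is $\kappa$ such that, near $(0,0)$ and for all $s\ge0$,
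$$\|\mathcal F_\varepsilon(v)\|_s\le C_s(1+\|v\|_{s+\kappa}),\qquad \|D\mathcal F_\varepsilon(v)h\|_s\le C_s\big(\|h\|_{s+\kappa}+\|v\|_{s+\kappa}\|h\|_\kappa\big).\tag{3}$$
Moreover, the first two derivatives in $(\varepsilon,v)$ are bounded from $H^{s+\kappa}$ to $H^s$ when $\|v\|_{s+\kappa}\le1$.

The matrix above gives $\langle\partial_\Omega D_uF\,Y,Y\rangle\neq0$. With Lemma 3.1, this shows that $D\mathcal F_0(0)$ is bijective on $\mathcal S$ and injective on distributions with the same symmetries. Hence $\mathcal F_\varepsilon(v)=0$ has a unique formal power series solution without constant term. Let $v^a(\varepsilon)$ be its truncation after $\varepsilon^2$, so that
$$\mathcal F_\varepsilon(v^a(\varepsilon))=O(\varepsilon^3).\tag{4}$$
Put $X_\varepsilon=X(\varepsilon,v^a(\varepsilon))$. By uniqueness, the rotation through $\pi/m$ takes $X_\varepsilon$ to $X_{-\varepsilon}$.

## 4 Normal form of the linearised operator

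We identify pairs of real functions with complex functions and put $K=-i\partial_\theta$. Then $\mathcal S$ is the real span of the functions $P_l^{|k|}e^{ik\theta}$ with indices (2).

**Theorem 4.1.** *Fix $J$. For $X=(u,\Omega)$ near $X_0$ there is an invertible real-linear operator $\mathcal A(X)$ such that*
$$\mathcal A^*\,D_uF\,\mathcal A=Z-K+\mathcal R .$$
*All these operators respect the symmetries of $\mathcal S$, and:*

*i. $Z(X)\in\Psi^{1/2}$ is Hermitian, positive and elliptic, commutes with $K$, and depends smoothly on $X$. It does not change when $X$ is rotated through $\pi/m$.*

*ii. $Z_0=Z(X_0)$ equals $\omega_l/\Omega_0$ on harmonics of degree $l\geq2$, and $1$ for $l\le1$.*

*iii. $\mathcal R(X):H^{-J}\to H^J$ is bounded, and continuous in norm at $X_0$.*

*iv. The orbits of $w$ are closed, and become the parallels in the new coordinates. If $\mathsf T$ is the period and $t$ the time along the orbit, the principal symbol of $Z$ at the covectors $\pm d\vartheta$ is*
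$$\zeta(\vartheta)=\frac1{2\pi}\int_0^{\mathsf T}\big(a\,\sigma_G(d\vartheta)\big)^{1/2}dt .\tag{5}$$

*Proof.* **Step 1: the surface flow.** By the $m$-fold symmetry, $w$ vanishes at the poles. It therefore lifts to a smooth field on $[0,\pi]\times S^1$ close to $-\Omega\partial_\theta$. The reflection $\theta\mapsto-\theta$ reverses $w$, and every orbit meets the two fixed meridians. So every orbit closes after one turn.

We claim that $\mathsf T$ is smooth on $S^2$, jointly with any parameter on which $X$ depends smoothly. This is clear in polar coordinates. At a pole the symmetries force the linear part of $w$ to be an infinitesimal rotation. For any $n$, the Poincaré normal form gives local coordinates, smooth in the parameter, in whose polar form
$$\dot\rho=O(\rho^{n+1}),\qquad \dot\theta=g(\rho^2)+O(\rho^n),\qquad g(0)\ne0 .$$
The resonant radial terms vanish because the orbits are closed. Hence $\mathsf T-2\pi/|g(\rho^2)|$ is $\rho^n$ times a smooth function of $(\rho,\theta)$, and $\mathsf T$ is of class $C^{n-1}$. The claim follows.

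Let $\lambda=2\pi/\mathsf T$. The flow $g_t$ of $-w/\lambda$ is $2\pi$-periodic and close to the rotation $R_t$ about the axis. Define $\Phi^{-1}(x)$ by normalising the vector $\int_0^{2\pi}R_{-t}g_t(x)\,dt\in\mathbb R^3$. Then $\Phi$ is a diffeomorphism near the identity, and $g_t\circ\Phi=\Phi\circ R_t$. In the unknowns
$$\tilde\eta=(\operatorname{Jac}\Phi)\,(\lambda\eta')\circ\Phi,\qquad\tilde\chi=\chi\circ\Phi,$$
the quadratic form of $\mathcal L$ becomes that of
$$\begin{pmatrix}\tilde A&-\partial_\theta\\ \partial_\theta&\tilde G\end{pmatrix},\qquad \tilde A\in\Psi^0,\quad\tilde G\in\Psi^1 .$$
The principal symbols of $\tilde A,\tilde G$ are positive and even. Their product is $a\sigma_G/\lambda^2$, transported by $\Phi$.

**Step 2: complex coordinates.** Add to $\tilde A$ and $\tilde G$ fixed finite-rank operators, so that at $X_0$ both equal $1$ in degrees $l\le1$. The opposite terms go into $\mathcal R$.

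Using an $O(3)$-equivariant quantisation, choose a real symmetric $M\in\Psi^{-1/4}$, smooth in $X$, with principal symbol $(\sigma_{\tilde A}/\sigma_{\tilde G})^{1/4}$ and equal to $(\tilde A\tilde G^{-1})^{1/4}$ at $X_0$. It is invertible near $X_0$. In the unknown $M\tilde\eta+iM^{-1}\tilde\chi$, the operator is
$$-K+\Lambda+\Theta .$$
Here $\Lambda$ is Hermitian and agrees modulo $\Psi^0$ with the real operator $\Lambda_1=M\tilde GM$, while $\Theta$ is antilinear, symmetric and of order $0$. At $X_0$ we have $\Lambda=Z_0$ and $\Theta=0$.

**Step 3: the antilinear part.** Suppose $\Theta$ has order $\alpha\le0$, and put
$$\Gamma=-\tfrac14(\Lambda_1^{-1}\Theta+\Theta\Lambda_1^{-1}).$$
This operator is antilinear, symmetric and of order $\alpha-\frac12$. Thus $e^\Gamma\in\Psi^0$ is symplectic, and congruence by it is given by a Lie series. The first term of the series is
$$i[\partial_\theta,\Gamma]+\Gamma(\Lambda+\Theta)+(\Lambda+\Theta)\Gamma,$$
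which equals $-\Theta$ modulo order $\alpha-\frac12$. The later terms have order at most $\alpha-\frac12$. After finitely many such steps the antilinear part can be put into $\mathcal R$.

**Step 4: averaging.** Suppose $\Lambda=Z+E$, where $Z$ commutes with $K$, and $E$ is Hermitian of order $\alpha\le\frac12$ with zero average under rotations about the axis. The Hermitian operator
$$W=\frac1{2\pi}\int_0^{2\pi}t\,e^{t\partial_\theta}Ee^{-t\partial_\theta}dt\in\Psi^\alpha$$
solves $[\partial_\theta,W]=E$. By the usual commutator estimate, the unitary group $e^{itW}$ is bounded on every $H^s$.

In the Lie series of $e^{-iW}(-K+\Lambda)e^{iW}$, the term $E$ cancels and the new terms have order at most $\alpha-\frac12$. Each further commutator lowers the order by at least $\frac12$. So we may truncate the series and put its integral remainder into $\mathcal R$. We add the average of the new terms to $Z$ and repeat finitely many times.

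The final $Z$ is a finite sum of averaged commutators and of the average of $\Lambda$, and it differs from the latter by an element of $\Psi^0$. This gives its smoothness and (5). All the generators vanish at $X_0$, which gives ii and iii, and positivity near $X_0$. Each step respects the symmetries of $\mathcal S$ and is equivariant under the rotation through $\pi/m$. Since $Z$ commutes with that rotation, i follows. ∎

## 5 The small divisors

For $k\in m\mathbb Z$, let $z_{k,l}(X)$, $l=|k|,|k|+2,\dots$, be the eigenvalues of $Z$ on $\mathcal S\cap\ker(K-k)$, in increasing order. The divisors are
$$d_{k,l}=z_{k,l}-k .$$
By the min-max principle, for $X,X'$ near $X_0$ and $l\geq 2$,
$$z_{k,l}\asymp\sqrt l,\qquad |d_{k,l}(X)-d_{k,l}(X')|\le C\sqrt l\,\|X-X'\|_{s_0}.\tag{6}$$
In particular $|d_{k,l}|\ge1$ unless $|k|\le C_1\sqrt l$. By Theorem 4.1, $Z(X_\varepsilon)$ is even in $\varepsilon$, so
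$$Z(X_\varepsilon)=Z_0+\varepsilon^2Z_2+O(\varepsilon^4)\quad\text{in }\Psi^{1/2}.\tag{7}$$
In Appendix B we prove the non-degeneracy condition: along $X_\varepsilon$,
$$\frac{\Omega_0}{\pi}\int_0^\pi\zeta\,d\vartheta=1+\frac{\tau_m}2\varepsilon^2+O(\varepsilon^3),\qquad \tau_m\ne0 .\tag{8}$$

**Lemma 5.1.** *There are $l_0>m$ and $c>0$ such that the following holds for $l\ge l_0$ and $|k|\le C_1\sqrt l$.*

*i. Near $X_0$, $\partial_\Omega d_{k,l}\le-c\sqrt l$ for almost every $\Omega$.*

*ii. Let $\bar\varepsilon$ be small, and fix $x\in\mathcal S$ with $\|x\|_{s_0}\le\bar\varepsilon^2$. Then, for almost every $\varepsilon\in[\bar\varepsilon/2,\bar\varepsilon]$,*
$$\operatorname{sign}(\tau_m)\,\frac{d}{d\varepsilon}\,d_{k,l}\big(X(\varepsilon,v^a(\varepsilon)+x)\big)\ge c\,\bar\varepsilon\sqrt l .$$

*Proof.* Along a smooth curve, $z=z_{k,l}$ is Lipschitz. Its derivative is almost everywhere $\langle\dot Ze,e\rangle$ for some unit vector $e$ with $Ze=ze$ and $Ke=ke$. Ellipticity gives $\|e\|_\alpha\asymp z^{2\alpha}$ for $|\alpha|\le\frac12$.

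At $X_0$, the principal symbol of $\partial_\Omega Z$ is $-\Omega_0^{-2}|\xi|^{1/2}$. Hence $\partial_\Omega Z\le-cZ+C$ near $X_0$, and i follows.

For ii, consider the principal symbol of $Z_2$. It differs from its average along great circles by a Poisson bracket with $|\xi|^{1/2}$. The hypersurface $\xi(\partial_\theta)=0$ consists of the great circles through the poles, and on it the average equals $\frac12\tau_m\Omega_0^{-1}|\xi|^{1/2}$ by (8). Rotations act freely on $T^*S^2\setminus0$, so the symbol $\xi(\partial_\theta)$ of $K$ vanishes simply there, also over the poles. Dividing by it, we obtain
$$Z_2=\tfrac12\tau_mZ_0+i[Z_0,E_1]+E_2K+E_3,\qquad E_1\in\Psi^1,\ E_2\in\Psi^{-1/2},\ E_3\in\Psi^0 .$$
Along the curve in ii we have $Z-Z_0=O(\varepsilon^2)$ and $\dot Z=2\varepsilon Z_2+O(\varepsilon^2)$. Since $e$ is an eigenvector of $Z$,
$$\langle[Z_0,E_1]e,e\rangle=\langle[Z_0-Z,E_1]e,e\rangle=O(\varepsilon^2z).$$
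Also $\langle E_2Ke,e\rangle=O(k/z)=O(1)$. Therefore $\dot z=\varepsilon\big(\tau_mz+O(\varepsilon z)+O(1)\big)$. ∎

## 6 Inversion of the linearised operator

We say that $X$ is *non-resonant* if $|d_{k,l}(X)|\ge l^{-12}$ for all pairs (2) with $l\ge l_0$. Put $b=\kappa+15$, and fix $J=20b+30$ in Theorem 4.1.

**Theorem 6.1.** *Let $(\varepsilon,v)$ be near $(0,0)$, with $X(\varepsilon,v)$ non-resonant. Then $L=D\mathcal F_\varepsilon(v)$ is invertible on $\mathcal S$, and for every $s\ge20b$*
$$\|L^{-1}f\|_\kappa\le C\|f\|_b,\qquad \|L^{-1}f\|_s\le C_s\big(\|f\|_{1.1s}+\|v\|_{1.1s+\kappa}\|f\|_b\big).\tag{9}$$
*The neighbourhood does not depend on $s$.*

*Proof.* **Step 1: localisation in frequency.** Let $\langle D\rangle$ be the multiplier $l+1$, and let $\Delta_j$ be its spectral projector on $[2^j,2^{j+1})$. An operator $Q$ is *banded of order $\alpha$* if $\|\Delta_iQ\Delta_j\|\le C2^{\alpha i}$ and these blocks vanish for $|i-j|>C$. It then maps $H^{s+\alpha}$ to $H^s$ for every $s$.

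A family of operators is *local* if, for each $n$ and uniformly near $X_0$, it is the sum of a banded operator of fixed order and an operator bounded from $H^{-n}$ to $H^n$. Products and adjoints of local families are local.

Let $P\in\Psi^1$ be positive and elliptic, and let $\Delta_j^P$ be its dyadic spectral projectors. By the functional calculus [20, Ch. XII], a smooth dyadic cut-off of $P$ is a pseudo-differential operator whose symbol is supported, to all orders, where $|\xi|\asymp2^j$. Hence
$$\|\Delta_i\Delta_j^P\|\le C_n2^{-n\max(i,j)}\qquad\text{for }|i-j|>C .\tag{10}$$
The constants depend on the ellipticity and on finitely many seminorms of $P$.

It follows that a unitary family $V$ is local of order $0$ whenever $V^*\langle D\rangle V$ is such an operator. This applies to composition with $\Phi$, weighted by $(\operatorname{Jac}\Phi)^{1/2}$. By the Lie series it also applies to $e^{iW}$. The other factors of $\mathcal A$ are pseudo-differential. So $\mathcal A$ and $\mathcal A^{-1}$ are local of order $\frac14$.

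Let $\mathcal T$ be $Z-K$ plus the eigenprojector with indices $(m,m)$. By Lemma 3.1, its finitely many eigenvalues with $l<l_0$ stay away from zero. At non-resonant points, $\mathcal T^{-1}$ commutes with $P=Z^2$ and has norm $O(2^{12j})$ on the range of $\Delta_j^P$ in $\mathcal S$. By (10) it is local of order $12$. By the resolvent identity, it tends to $\mathcal T(X_0)^{-1}$ in the norm $H^{15}\to L^2$ as $X\to X_0$.

**Step 2: the inverse in low norms.** The operator $L$ differs from $D_uF$ by a smoothing operator of rank one. Thus $\mathcal A^*L\mathcal A=\mathcal T+\mathcal R_1$, where $\mathcal R_1:H^{-J}\to H^J$ is continuous at $(0,0)$.

The operator $I+\mathcal T^{-1}\mathcal R_1$ converges in norm on $L^2$ to its value at $(0,0)$. That value is a compact perturbation of the identity, and it is injective because $D\mathcal F_0(0)$ is. So $I+\mathcal T^{-1}\mathcal R_1$ is uniformly invertible, and
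$$(\mathcal T+\mathcal R_1)^{-1}=\mathcal T^{-1}-\mathcal T^{-1}\mathcal R_1\mathcal T^{-1}+\mathcal T^{-1}\mathcal R_1(I+\mathcal T^{-1}\mathcal R_1)^{-1}\mathcal T^{-1}\mathcal R_1\mathcal T^{-1}.$$
Consequently $L$ has a two-sided inverse
$$L^{-1}=Q+R,\qquad Q\text{ banded of order }13,\qquad R:L^2\to H^{20b},$$
with uniform bounds. This gives the first estimate in (9). We now fix the neighbourhood.

**Step 3: high norms.** Let $f\in\mathcal S$ and $h=L^{-1}f$, so that $h\in H^{20b}$. Suppose $h\in H^s$ for some $s\ge20b$, and put $\delta=10b/s$. For $N=2^j$, split $h=h'+h''$, where $h'$ contains the degrees below $N^{1-\delta}$. For $N$ large in terms of $s$,
$$\Delta_jh=\Delta_jh''=\Delta_jQf-\Delta_jQLh'+\Delta_jRLh''.$$
By (3), the $L^2$ norms of the three terms are bounded by constants times
$$N^{13-1.1s}\|f\|_{1.1s},$$
$$N^{13-1.1s}\big(N^{(1-\delta)(0.1s+\kappa)}\|h\|_s+\|v\|_{1.1s+\kappa}\|h\|_\kappa\big),$$
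$$N^{-20b+(1-\delta)(\kappa-s)}\|h\|_s .$$
Since $\delta s=10b$, each total exponent of $N$ is at most $-s-2$. Summing over $j$ gives
$$\|h\|_{s+1}\le C_s\big(\|h\|_s+\|f\|_{1.1s}+\|v\|_{1.1s+\kappa}\|h\|_\kappa\big).$$
By induction $h$ is smooth. Interpolating $\|h\|_s$ between $\|h\|_{s+1}$ and $\|h\|_\kappa$ gives the second estimate in (9). ∎

## 7 Existence of the figures

*Proof of Theorem 3.2.* Fix $s_0\ge20b$ large enough for all the preceding statements. Put $s_1=3s_0+2\kappa$ and $s=300s_1$. We work with $\varepsilon\in[\bar\varepsilon/2,\bar\varepsilon]$, where $\bar\varepsilon$ is small, and set
$$\ell_{-1}=0,\qquad\ell_0=\bar\varepsilon^{-1/4},\qquad \ell_{n+1}=\ell_n^{3/2},\qquad N_n=\ell_n^{30/s}\qquad(n\geq0).$$
Thus $N_n^{s_1}=\ell_n^{0.1}$. Let $\Pi_n$ be the projector on degrees at most $N_n$. We write $d_{k,l}(\varepsilon,v)$ for $d_{k,l}(X(\varepsilon,v))$.

**The iteration.** Starting from $v_0=v^a(\varepsilon)$, we construct $v_n\in\mathcal S$ with
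$$e_n:=\|\mathcal F_\varepsilon(v_n)\|_b\le\ell_n^{-10},\qquad \|v_n\|_{1.1s+\kappa}\le\ell_n^7,\qquad \|v_{n+1}-v_n\|_{s_1}\le\ell_n^{-9.8}.\tag{11}$$
The first two bounds hold for $n=0$ by (4). Having reached $v_n$, we discard $\varepsilon$ unless
$$|d_{k,l}(\varepsilon,v_n)|\ge2l^{-9}\qquad\text{for all } k \text{ and all } l\ge l_0 \text{ with }\ell_{n-1}<l\le\ell_n .\tag{12}$$

Suppose $\varepsilon$ has not been discarded. By (6), (11) and the conditions (12) imposed so far,
$$|d_{k,l}(\varepsilon,v_n+\nu Y)|\ge l^{-9}\qquad\text{for } l_0\le l\le\ell_n,\quad |\nu|\le\ell_n^{-10}.\tag{13}$$
Adding $\nu Y$ only changes $\Omega$. By Lemma 5.1 i, the $\nu$ for which $|d_{k,l}|<l^{-12}$ for some $k$ and some $l>\ell_n$ form a set of measure $O(\ell_n^{-11})$. Hence some $|\nu|\le\ell_n^{-10}$ gives a non-resonant point. Such $\nu$ form a closed set, and we take one, $\nu_n$, of least modulus. Define
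$$L_n=D\mathcal F_\varepsilon(v_n+\nu_nY),\qquad h_n=L_n^{-1}\mathcal F_\varepsilon(v_n),\qquad v_{n+1}=v_n-\Pi_nh_n .$$

By (3) and (9), $\|h_n\|_\kappa\le Ce_n$ and $\|h_n\|_s\le C\ell_n^7$. Therefore
$$\|\Pi_nh_n\|_{s_1}\le C\ell_n^{0.1}e_n,\qquad\|\Pi_nh_n\|_{1.1s+\kappa}\le CN_n^{0.1s+\kappa}\ell_n^7\le C\ell_n^{10.1}.$$
Taylor's formula gives
$$e_{n+1}\le CN_n^{b+\kappa-s}\|h_n\|_s+C\ell_n^{0.2}(|\nu_n|+e_n)e_n\le C\ell_n^{-19.8}.\tag{14}$$
For small $\bar\varepsilon$ these bounds propagate (11). In particular $x_n=v_n-v^a$ satisfies $\|x_n\|_{s_1}\le2\bar\varepsilon^{2.45}$.

**The discarded set.** By (6) and (7), the divisors at $v_n$ differ from their values at $X_0$ by $O(\bar\varepsilon^2\sqrt l)$. By Lemma 3.1, with $l_0$ large, (12) can fail only for $l>c/\bar\varepsilon$, and hence only for $n\ge1$.

Fix such a pair $(k,l)$ and the corresponding $n$. Suppose that $\varepsilon$ and $\varepsilon'$ both reach step $n$ and violate (12) for this pair. Put
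$$\xi=x_n(\varepsilon')-x_n(\varepsilon),\qquad \mathcal G(\varepsilon,x)=\mathcal F_\varepsilon(v^a(\varepsilon)+x).$$
In the norm of index $1.1s_0$, both residuals are $O(\ell_n^{-9})$ by interpolation, and $\partial_\varepsilon\mathcal G=O(\bar\varepsilon^2)$ by (4) and the bound on $x_n$. The point at which $L_{n-1}(\varepsilon)$ is evaluated lies within $\ell_n^{-6}$ of $v_n(\varepsilon)$ in $H^{s_1}$. Hence
$$\|L_{n-1}(\varepsilon)\xi\|_{1.1s_0}\le C\big(\bar\varepsilon^2|\varepsilon-\varepsilon'|+\ell_n^{-6}+\|\xi\|^2_{1.1s_0+\kappa}\big).$$
Apply (9) with index $s_0$. The quadratic term is at most $\|\xi\|_{s_0}\|\xi\|_{s_1}$ and can be absorbed, so
$$\|\xi\|_{s_0}\le C\big(\bar\varepsilon^2|\varepsilon-\varepsilon'|+\ell_n^{-6}\big).$$
Lemma 5.1 ii with $x=x_n(\varepsilon)$, together with (6), now gives
$$c\,\bar\varepsilon\sqrt l\,|\varepsilon-\varepsilon'|\le4l^{-9}+C\sqrt l\,\big(\bar\varepsilon^2|\varepsilon-\varepsilon'|+l^{-6}\big).$$
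So the amplitudes discarded on account of $(k,l)$ lie in an interval of length $C\bar\varepsilon^{-1}l^{-6}$. Summing over $|k|\le C_1\sqrt l$ and $l>c/\bar\varepsilon$, the total length is $O(\bar\varepsilon^{3.5})$. We define $\mathcal E$ by removing these intervals from each dyadic range of amplitudes.

**Smoothness.** Let $\varepsilon\in\mathcal E$ and $s'\ge s$. By (3) and (9), the quantity $1+\|v_n\|_{1.1s'+\kappa}$ grows at most by a factor $CN_n^{0.1s'+\kappa}$ at each step. Hence $\|h_n\|_{s'}=O(N_n^{s'/4})$. We may use $s'$ instead of $s$ in the first term of (14), which therefore decays faster than every power of $\ell_n$.

Suppose $e_n=O(\ell_n^{-\alpha})$ for some $\alpha\ge10$. Then $\|v_j-v_n\|_{s_0}=O(\ell_n^{0.1-\alpha})$ for all $j\geq n$. Apply (13) with a large index $j$, and use (6). For large $n$ we find
$$|d_{k,l}(\varepsilon,v_n+\nu Y)|\ge\tfrac12l^{-9}\qquad\text{for } l_0\le l\le\ell_n^{\alpha/10},\quad|\nu|\le\ell_n^{-\alpha}.$$
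The argument that produced $\nu_n$, with $\ell_n^{\alpha/10}$ in place of $\ell_n$, gives $|\nu_n|\le\ell_n^{-\alpha}$ by minimality. Then (14) improves $\alpha$ to $1.3\alpha$.

Thus $e_n$ decays faster than every power of $\ell_n$, and $v_n$ converges in $C^\infty$ to a zero $v$ of $\mathcal F_\varepsilon$. The expansions in the theorem follow from $\|v-v^a\|_{s_1}=O(\varepsilon^{2.45})$ and Appendix A. The positivity of $\sigma_m$ is checked in Appendix B. ∎

## 8 Conclusions

Steady rotation with internal motion does not depend on Dirichlet's ansatz. Infinitely many families of non-ellipsoidal figures leave the ball, the point where Riemann's irrotational sequence begins. Each figure is a smooth solution of the free-boundary Euler–Poisson equations, periodic in time in the inertial frame.

The theorem has some limits. It omits a thin set of amplitudes and makes no assertion about stability. It also omits $m=5$, where $\omega_{16}=2\omega_5$ and the harmonic of degree $16$ and order $10$ enters the kernel. Figures with vorticity, and branches issuing from a triaxial Riemann ellipsoid, are not treated.

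## Appendix A. Expansion of the formal branch

Let $\langle\cdot\rangle$ be the mean over $S^2$, and put
$$\varrho=\sin^m\vartheta,\qquad p=\varpi^m\cos m\theta,\qquad\tilde p=\varpi^m\sin m\theta,$$
$$S_l=\frac3{2l+1},\qquad q=1-S_m=m\Omega_0^2,\qquad\gamma=\frac q{8m},$$
$$I_n=\langle\sin^{2n}\vartheta\rangle=\frac{(2n)!!}{(2n+1)!!},\qquad\mu_n=4^{-n}\binom{2n}n .$$
We have $\varrho^2=\sum c_lP_l(\cos\vartheta)$, summed over even $l\le2m$, with
$$c_{2j}=(-1)^j(4j+1)\,\mu_jI_m\prod_{i=1}^j\frac{m+1-i}{m+i+\frac12}.$$
We also use $\Delta_{S^2}\varrho^2=4m^2\sin^{2m-2}\vartheta-2m(2m+1)\varrho^2$.

Write the boundary as $r=e^f$, with $f=\varepsilon f_1+\varepsilon^2f_2+\varepsilon^3f_3+\cdots$. The function $U-r^2/2$ is harmonic in $D$. Expanding it about the origin gives
$$U=\frac{r^2-3}2-\sum_lS_l\,r^l\,\pi_l\Big(\frac{e^{(2-l)f}-1}{2-l}\Big),\tag{A.1}$$
where $\pi_l$ projects on degree $l$ and the quotient means $f$ when $l=2$.

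**Second order.** We claim that
$$\varphi=\varepsilon\Omega\tilde p+\varepsilon^3\varphi_3+\cdots,\qquad B=\frac{r^2-1}2-\varepsilon p+\varepsilon^2B_2+\varepsilon^3B_3+\cdots,\tag{A.2}$$
where $B_2=\frac12mq\,\varpi^{2m-2}+H$ and $H$ is harmonic and axisymmetric.

Indeed, the relative velocity $\Omega(\varepsilon\nabla\tilde p-\partial_\theta)$ is horizontal and annihilates $r^2/2-\varepsilon p$. So the kinematic condition holds on $B=0$ up to $O(\varepsilon^3)$. The equation $B=0$ gives
$$f_1=\varrho\cos m\theta,\qquad f_2=(m-1)f_1^2-B_2|_{r=1}.$$
The $\theta$-average of $f_2$ is $\bar f_2=-\gamma\Delta_{S^2}\varrho^2-H|_{r=1}$. The $\theta$-dependent parts of $f_2$ and $f_1^2$ have degree $2m$, and they cancel in (A.1). The axisymmetric part of (A.1) is satisfied by
$$H=\sum_lh_lc_lr^lP_l,\qquad h_l=\frac{3\big(l-2-4\gamma l(l+1)\big)}{8(l-1)}=\frac{3(2m-l)\big((m-1)l-2m-1\big)}{8m(2m+1)(l-1)}.\tag{A.3}$$
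The claim follows from the uniqueness of the formal solution.

**Third order.** Write $\Omega^2=\Omega_0^2(1+\sigma_m\varepsilon^2+\cdots)$. Changing $\varepsilon$ by $O(\varepsilon^3)$, we may assume that $\varphi_3$ has no component along $\tilde p$. For functions on $r=1$ put $[g]=2\langle f_1g\rangle/I_m$, and let
$$\mathcal N(x)=[f_3]+x[f_1f_2]+\tfrac16x^2[f_1^3].$$
The definition of $B$ with (A.1), the equation $B=0$, and the kinematic identity $\int_D(\nabla\varphi\cdot\nabla\tilde p-\Omega\tilde p_\theta)=0$ give, respectively,
$$[B_3]=-q\sigma_m-S_m\mathcal N(2-m),$$
$$[f_3]+(2-m)[f_1f_2]+\tfrac16(4-3m^2)[f_1^3]+[f_1\partial_rB_2]+[B_3]=0,$$
$$\mathcal N(m+3)=\frac{2m}{I_m}\Big\langle\sin^{2m-2}\vartheta\,\Big(\bar f_2+\frac{2m+1}4\varrho^2\Big)\Big\rangle .$$
Here $I_m[f_1^3]=\frac34I_{2m}$ and $I_m[f_1f_2]=\langle\varrho^2\bar f_2\rangle+\frac14(m-1)I_{2m}$. Eliminating $[f_3]$ and $[B_3]$, and using $4mI_{2m-1}=(4m+1)I_{2m}$, we get
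$$\sigma_mI_m=\frac{4m^2-5m-2}4I_{2m}+\frac{\langle\bar f_2\Delta_{S^2}\varrho^2\rangle}{2m}+\frac{\langle\varrho^2\partial_rH\rangle}q .$$
In terms of the Legendre coefficients,
$$\sigma_m=\frac{4m^2-5m-2}4\,\frac{I_{2m}}{I_m}+\frac1{I_m}\sum_l\frac{c_l^2}{2l+1}\Big(h_l\Big(\frac lq+\frac{l(l+1)}{2m}\Big)-\frac{\gamma\,l^2(l+1)^2}{2m}\Big).\tag{A.4}$$

**Remark A.1.** For $m=2$ we have $h_4=0$, so the surface is an ellipsoid to second order, and (A.4) gives $\sigma_2=18/49$. This agrees with the expansion of Riemann's irrotational sequence.

## Appendix B. The non-degeneracy condition

**Lemma B.1.** *The expansion (8) holds with*
$$\tau_m=-\sigma_m+\frac{9m^2-2m-3}8\,\mu_{m-2}+m(m-1)q\,\mu_{m-1}+\sum_ll\,h_lc_l\,\mu_{l/2}^2 .\tag{B.1}$$
*For every $m\ge3$ we have $\sigma_m>0$ and $\tau_m\ne0$.*

*Proof.* Let $\beta(x_3)$ be the even polynomial that equals $B_2$ on the unit sphere. Up to $O(\varepsilon^3)$, we may replace $X_\varepsilon$ by the potential $\varepsilon\Omega\tilde p$ and the surface
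$$r^2-2\varepsilon p+2\varepsilon^2\beta(x_3)=1 .$$
The streamlines on this surface are its horizontal sections. Label them by $x_3=r_0\cos\vartheta$, where $r_0$ is the polar radius. This label differs from the one in Theorem 4.1 by a smooth reparametrisation of $[0,\pi]$ that is even in $\varepsilon$. Such a change adds to $\zeta$, at order $\varepsilon^2$, the derivative of a function vanishing at both ends, so it does not affect (8).

A streamline has the equation
$$\varpi^2-2\varepsilon p=E,\qquad E=r_0^2\sin^2\vartheta-2\varepsilon^2\big(\beta-\beta(1)\big)+O(\varepsilon^3).$$
It encloses an area $\pi A$, with $A=E+m\varepsilon^2E^{m-1}+O(\varepsilon^3)$. The horizontal flow is Hamiltonian, so $\Omega\mathsf T/2\pi=\partial_EA$, and the time average of $2p$ is $\partial_\varepsilon A/\partial_EA$. To the order needed,
$$\frac{\Omega\mathsf T}{2\pi}=1+m(m-1)\varepsilon^2E^{m-2},\qquad \overline{p}=m\varepsilon E^{m-1},\qquad\overline{p^2}=\tfrac12E^m .$$

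Up to $O(\varepsilon^3)$, $\nabla B$ is normal to the surface. Hence $a\,\sigma_G(dx_3)$ is $|\nabla B|$ times the length of $dx_3$ on $\partial D$, which is the length of the horizontal gradient $\nabla_hB$. By (A.2),
$$|\nabla_hB|^2=E-2(m-1)\varepsilon p+\varepsilon^2\big(m^2E^{m-1}+2\varpi\partial_\varpi B_2\big)+O(\varepsilon^3).$$
Expanding the fourth root of this expression in (5), we obtain
$$\Omega\zeta=1+\varepsilon^2\Big(\frac{9m^2-2m-3}{16}\sin^{2m-4}\vartheta+\frac{\partial_\varpi B_2}{2\varpi}-\frac{\beta-\beta(1)}{2\sin^2\vartheta}\Big)+O(\varepsilon^3).$$
The expansion is uniform up to the poles because the symbol of $Z$ is smooth.

On the sphere, $\varpi^{-1}\partial_\varpi=\partial_r+\cot\vartheta\,\partial_\vartheta$. After an integration by parts, the last two terms have the same integral over $(0,\pi)$ as $\frac12\partial_rB_2$. The means of $\sin^{2n}\vartheta$ and $P_{2j}(\cos\vartheta)$ over $(0,\pi)$ are $\mu_n$ and $\mu_j^2$. This proves (B.1).

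For small $m$, the finite rational sums (A.4) and (B.1) have the following values, rounded to two decimals.

| $m$ | 3 | 4 | 5 | 6 |
|---|---|---|---|---|
| $\sigma_m$ | 3.21 | 7.47 | 13.14 | 20.22 |
| $\tau_m$ | 2.66 | 1.34 | −0.81 | −3.92 |

Now let $m\ge7$. We have
$$\sum_l\frac{c_l^2}{2l+1}=I_{2m}\le\frac14,\qquad\sum_l\frac{l(l+1)c_l^2}{2l+1}=\langle|\nabla\varrho^2|^2\rangle=mI_{2m}.$$
Also $\gamma l(l+1)\le(m-1)/2$ for $l\le2m$. By (A.3), $h_l\ge0$ for $4\le l\le2m$, while $h_2(2/q+3/m)\ge-\frac12$. Since $\sqrt n\,I_n$ is increasing, $I_{2m}/I_m\ge1/\sqrt2$. Inserting these bounds in (A.4) gives
$$\sigma_m\ge\frac{4m^2-6m-3}{4\sqrt2}.$$

For $2\le l\le2m$ we have $|h_l|\le\frac38$ and $\mu_{l/2}^2\le2/(\pi l)$. By the Cauchy–Schwarz inequality, the last sum in (B.1) is at most
$$\tfrac14\sum_l|c_l|\le\tfrac14\sqrt{(m+1)(2m+1)I_{2m}}\le\frac m4 .$$
Finally $\mu_{m-1}\le\mu_{m-2}\le\mu_5<\frac14$. Therefore
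$$\tau_m\le\frac{17m^2}{32}-\frac{4m^2-6m-3}{4\sqrt2}<0\qquad(m\ge7).\qquad∎$$
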